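\documentclass[oneside,a4paper]{amsart}
\usepackage[a4paper,width=15cm,height=24cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{lemdef}[thm]{Lemma and Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}{Fact}

\title[Bonnet tori in spherical and hyperbolic space]{Bonnet tori in spherical and hyperbolic space from folded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

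\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}\small
\textbf{Abstract.} We solve the global Bonnet problem in hyperbolic 3-space and in the 3-sphere. Every open subset of either space contains two real analytic immersed tori with the same metric and the same non-constant mean curvature function, such that no open piece of one is congruent to a piece of the other. Together with the known Euclidean examples, this shows that the bound of Lawson and Tribuzy is attained in every space form. The tori are obtained from a minimal annulus and its mirror image by a lifted-folding along closed asymptotic lines.
\end{minipage}
\end{center}

\section{Introduction}

\noindent Let $\Q_c$ be the complete simply connected 3-manifold of constant sectional curvature $c$. This paper constructs, for every $c\neq0$, two immersions $\tilde f^+,\tilde f^-:T^2\to\Q_c$ of a torus such that
\begin{itemize}
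\item[(1)] they have the same induced metric and the same non-constant mean curvature function, and
\item[(2)] no isometry of $\Q_c$ maps an open piece of $\tilde f^+$ into the image of $\tilde f^-$.
\end{itemize}
The question whether metric and mean curvature determine a surface goes back to Bonnet. Two non-congruent immersions that share these data are called a \emph{Bonnet pair}. In 1981, Lawson and Tribuzy \cite{LT} proved that a compact oriented Riemannian surface has, up to congruence, at most two isometric immersions into $\Q_c$ with a given non-constant mean curvature function. Their theorem holds for all $c\in\R$. Whether a second immersion can occur is known as the \emph{global Bonnet problem}.

\medskip\noindent For $c=0$ this problem was solved by Bobenko, Hoffmann and Sageman-Furnas \cite{BHS1}, who found real analytic Bonnet pairs of tori in $\R^3$. Conditions that exclude a second immersion are given in \cite{JMN,Sab}; for ambient spaces of non-constant curvature see \cite{GMM}.

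In the 3-sphere, Springborn \cite{Spr} found compact Bonnet pairs among the helicoidal tori. The mate of such a torus is a reparametrized mirror image of it, so the two immersions are non-congruent as maps, but have congruent images. We are not aware of a compact example in the 3-sphere with non-congruent images, nor of any compact Bonnet pair in hyperbolic space.

The Euclidean solution does not carry over directly. It is based on the formula of Kamberov, Pedit and Pinkall \cite{KPP}, which expresses the differentials of a Bonnet pair as closed $\R^3$-valued 1-forms on an isothermic surface, so that closing the pair amounts to the vanishing of period integrals. For $c\ne0$ this formula is not available, and the periods are replaced by monodromies in the non-abelian groups $SO(4)$ and $SO(3,1)$.

\medskip\noindent Our main result is Theorem~\ref{thm_main}: \emph{for every $c\neq0$, each non-empty open subset of $\Q_c$ contains two real analytic immersed tori with properties (1) and (2).} The proof adapts a technique that was developed for nets with spherical curvature lines, which we recall first.

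\bigskip\noindent\textbf{Lifted-folding of curvature lines \cite{HS}.} Generalizing a construction of Ribaucour and Darboux, Hoffmann and Szewieczek generate discrete isothermic nets with spherical parameter lines from special nets in the plane. Each parameter line is moved as a whole by M\"obius transformations that commute with the evolution along neighbouring lines. This \emph{lifted-folding} has one free parameter for each pair of neighbouring lines, and it keeps closed lines closed. The construction of a torus therefore splits into two independent steps: close one family of curves in the unfolded net, then use the folding parameters to close the other. For smooth isothermic surfaces with planar curvature lines the folding is due to Darboux \cite{Dar}. The two-step closing was carried out in that case in \cite{BHS2}, and it underlies the tori of \cite{BHS1}.

\bigskip\noindent\textbf{Lifted-folding of asymptotic lines.} We apply this idea to the Bonnet pair itself, without passing through an isothermic surface. The planar net is replaced by a minimal surface in $\Q_c$, and the curvature lines by one family of its asymptotic lines. For a special class of minimal surfaces, every such line carries an infinitesimal isometry, normal to the surface, that commutes with the evolution of the frame along the line. Folding with these isometries produces surfaces that are no longer minimal and depend on an arbitrary plane curve. If the same curve is used to fold the minimal surface and its mirror image, the two results have equal metric and equal mean curvature.

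\bigskip\noindent The paper is organized in three steps.

\textbf{Section~\ref{sect_fold}} introduces the folding (Theorem~\ref{thm_fold}). It also shows that the infinitesimal isometries used for folding commute with the monodromy of the asymptotic lines. Under a non-degeneracy condition this forces the lines to close as soon as the metric is periodic (Proposition~\ref{prop_closed}).

In \textbf{Section~\ref{sect_periodic}} we find such periodic metrics. They correspond to closed orbits of a vector field on $\R^6$ with four first integrals. For $c=0$ we write down orbits in terms of Lam\'e functions; the use of a rhombic lattice to close them is taken from \cite{BHS2}. Because of the first integrals, only one scalar equation has to be solved to obtain closed orbits for small $c$ of either sign (Theorem~\ref{thm_periodic}). By scaling, the restriction to small $c$ is no loss.

In \textbf{Section~\ref{sect_tori}} we choose the plane curve so that both folded cylinders close at the same time. For this we use the maximal rank argument of geometric control theory \cite{Chow,Sus}. Enough freedom remains to exclude all congruences between the two tori.

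\bigskip\noindent\textbf{Technical framework.} We use frames with values in the group $G_c$ of orientation preserving isometries of $\Q_c$. An element of its Lie algebra $\mathfrak g_c$ is written as $(\rho\,|\,\tau)$, with rotational part $\rho\in\R^3$ and translational part $\tau\in\R^3$. The bracket is
\begin{equation}\label{equ_bracket}
[(\rho\,|\,\tau),(\rho'\,|\,\tau')]=(\rho\times\rho'+c\,\tau\times\tau'\ |\ \rho\times\tau'+\tau\times\rho').
\end{equation}
The matrix model and the standard facts that we need are collected in the Appendix. ``Analytic'' always means real analytic.

\section{Lifted-folding of minimal surfaces}\label{sect_fold}

\noindent This section describes the minimal surfaces that can be folded along their asymptotic lines, and the pairs of surfaces that result. Throughout, $J$ is an open interval with a base point $w_0$, and
\[
V(h):=\tfrac12\big(ce^{2h}+e^{-2h}\big),\qquad\text{so that}\qquad V'=ce^{2h}-e^{-2h},\quad V''=4V .
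\]

\subsection{Folding fields}

\begin{defi}
Let $c\in\R$. Two analytic functions $h,p$ of $(u,w)$ are called \emph{folding data} for the curvature $c$ if
\begin{gather}
h_{uu}+h_{ww}+V'(h)=0,\label{equ_gauss}\\
h_{ww}=p\,h_w,\qquad p_u=h_uh_w.\label{equ_p}
\end{gather}
\end{defi}

\begin{rem}
Where $h_w\ne0$, the equations (\ref{equ_p}) are locally equivalent to a Riccati equation $h_u=\alpha_1(u)e^h+\alpha_2(u)e^{-h}$. For harmonic $h$ this is Darboux's condition for isothermic surfaces with planar curvature lines \cite{Dar,BHS2}. Together with (\ref{equ_gauss}) it describes the metrics of minimal surfaces of Enneper type, see Wente \cite{Wen} and also \cite{FHM}. The surfaces that we fold are conjugate to those. We do not use the Riccati equation, because its coefficients may have poles where $h_w$ vanishes.
\end{rem}

For the rest of this section let $c\neq0$, and let $(h,p)$ be folding data on $\R\times J$. For $\eps=\pm1$ we define $\mathfrak g_c$-valued functions
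\begin{equation}\label{equ_UWZ}
\begin{aligned}
U^\eps&:=(\eps e^{-h},\,0,\,-h_w\ |\ e^h,\,0,\,0),\\
W^\eps&:=(0,\,-\eps e^{-h},\,h_u\ |\ 0,\,e^h,\,0),\\
Z^\eps&:=(p,\,-h_u,\,-\eps e^{-h}\ |\ 0,\,0,\,e^h).
\end{aligned}
\end{equation}
We often omit the superscript. By (\ref{equ_bracket}),
\begin{align*}
U_w-W_u&=(-\eps e^{-h}h_w,\,-\eps e^{-h}h_u,\,-h_{uu}-h_{ww}\ |\ e^hh_w,\,-e^hh_u,\,0),\\
[U,W]&=(-\eps e^{-h}h_w,\,-\eps e^{-h}h_u,\,V'(h)\ |\ e^hh_w,\,-e^hh_u,\,0).
\end{align*}
These agree by (\ref{equ_gauss}). Hence there are unique analytic frames $F^\eps:\R\times J\to G_c$ with
\[
F_u=FU,\qquad F_w=FW,\qquad F(0,w_0)=\Id .
\]
By Fact~\ref{fact_frame}, the first column $f^\eps$ of $F^\eps$ is an immersion into $\Q_c$ with fundamental forms $e^{2h}(du^2+dw^2)$ and $2\eps\,du\,dw$. Thus $f^+$ and $f^-$ are minimal surfaces, parametrized by asymptotic lines, and they are mirror images of each other.

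The equations (\ref{equ_p}) say that $Z$ commutes with the evolution along the $u$-lines:

\begin{lemdef}\label{lem_field}
The function $Y^\eps:=F^\eps Z^\eps(F^\eps)^{-1}$ depends only on $w$. We call $Y^\eps(w)\in\mathfrak g_c$ the \emph{folding field} of the asymptotic line $f^\eps(\cdot,w)$.
\end{lemdef}

\begin{proof}
We have $Y_u=F(Z_u+[U,Z])F^{-1}$, where
\begin{align*}
Z_u&=(p_u,\,-h_{uu},\,\eps e^{-h}h_u\ |\ 0,\,0,\,e^hh_u),\\
[U,Z]&=(-h_uh_w,\,-ph_w-V'(h),\,-\eps e^{-h}h_u\ |\ 0,\,0,\,-e^hh_u).
\end{align*}
The sum vanishes by (\ref{equ_gauss}) and (\ref{equ_p}).
\end{proof}

\subsection{The folded pair}
The role of the folding parameters of \cite{HS} is played by a plane curve. A \emph{folding curve} is an analytic curve $\R\ni v\mapsto(w(v),y(v))\in J\times\R$ parametrized by arc-length. We write
\[
w'=\cos\theta,\qquad y'=\sin\theta,
\]
so that $\theta'$ is its curvature.

\begin{thm}\label{thm_fold}
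Given a folding curve, let $\Phi^\eps:\R\to G_c$ be the solution of
\begin{equation}\label{equ_Phi}
(\Phi^\eps)'=y'\,\Phi^\eps\,Y^\eps(w),\qquad \Phi^\eps(0)=\Id .
\end{equation}
Then
\[
\tilde f^\eps(u,v):=\Phi^\eps(v)\,f^\eps(u,w(v))
\]
is an analytic immersion $\R^2\to\Q_c$ with fundamental forms
\begin{equation}\label{equ_forms}
\mathrm I=e^{2h}(du^2+dv^2),\qquad \II^\eps=e^h(A_1\,du^2+A_2\,dv^2)+2\eps\,du\,dv,
\end{equation}
where
\begin{equation}\label{equ_A}
A_1:=h_w\sin\theta,\qquad A_2:=\theta'+p\sin\theta,
\end{equation}
and $h,h_w,p$ are evaluated at $(u,w(v))$. In particular, $\tilde f^+$ and $\tilde f^-$ have the same metric and the same mean curvature $H=\frac12e^{-h}(A_1+A_2)$.

We call $\tilde f^\eps$ the \emph{lifted-folding} of $f^\eps$ along the folding curve.
\end{thm}

\begin{proof}
Let $R(\theta)\in G_c$ be the rotation $\exp(\theta,0,0\,|\,0,0,0)$. The conjugation $X\mapsto R^{-1}XR$ acts on both parts of $X=(\rho\,|\,\tau)$ by
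\[
(x_1,x_2,x_3)\mapsto(x_1,\ x_2\cos\theta+x_3\sin\theta,\ -x_2\sin\theta+x_3\cos\theta).
\]
The frame $\tilde F(u,v):=\Phi(v)F(u,w(v))R(\theta(v))$ has first column $\tilde f$. Since $\Phi$ does not depend on $u$,
\[
\tilde F^{-1}\tilde F_u=R^{-1}UR=(\eps e^{-h},\,-h_w\sin\theta,\,-h_w\cos\theta\ |\ e^h,0,0).
\]
Since $F^{-1}YF=Z$,
\begin{align*}
\tilde F^{-1}\tilde F_v&=R^{-1}(\sin\theta\,Z+\cos\theta\,W)R+(\theta',0,0\,|\,0,0,0)\\
&=(\theta'+p\sin\theta,\,-\eps e^{-h},\,h_u\ |\ 0,e^h,0).
\end{align*}
As $h_w\cos\theta$ is the $v$-derivative of $h(u,w(v))$, Fact~\ref{fact_frame} gives (\ref{equ_forms}).
\end{proof}

The expressions (\ref{equ_A}) have the same form as Darboux's for the curvatures of an isothermic surface with planar curvature lines, cf.\ \cite{BHS2}.

\subsection{Closed asymptotic lines}
Every $u$-line of $\tilde f^\eps$ is congruent to a $u$-line of $f^\eps$. So the first direction can be closed on the minimal surface, before a folding curve is chosen.

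Differentiating the folding field gives $Y'=F\dot ZF^{-1}$, where
\begin{equation}\label{equ_Zdot}
\dot Z:=Z_w+[W,Z]=\big(p_w+h_u^2+2V,\ ph_u-h_{uw},\ \eps e^{-h}(h_w+p)\ \big|\ -2\eps,\ 0,\ e^h(h_w-p)\big).
\end{equation}
For $X=(\rho\,|\,\tau)$ we put $\pi_\pm X:=\rho\pm\sqrt c\,\tau\in\C^3$.

\begin{defi}\label{def_nondeg}
The folding data are \emph{non-degenerate} if, at the point $(0,w_0)$,
\[
\det\big(\pi Z^\eps,\ \pi\dot Z^\eps,\ \pi Z^\eps\times\pi\dot Z^\eps\big)\neq0\qquad\text{for }\eps=\pm1\text{ and }\pi\in\{\pi_+,\pi_-\}.
\]
\end{defi}

\begin{prop}\label{prop_closed}
If the folding data are non-degenerate and $\ell$-periodic in $u$, then $f^+$, $f^-$ and all their lifted-foldings are $2\ell$-periodic in $u$.
\end{prop}

\begin{proof}
Since $U$ and $W$ are periodic, $F(u+\ell,w)=MF(u,w)$ with a constant $M\in G_c$. Since $Z$ is periodic and $Y$ does not depend on $u$, we get $MY(w)M^{-1}=Y(w)$ for all $w\in J$. Thus $M$ commutes with $Y(w_0)=Z(0,w_0)$ and with $Y'(w_0)=\dot Z(0,w_0)$. By Fact~\ref{fact_central}, $M=\pm\Id$.
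\end{proof}

\section{Periodic folding data}\label{sect_periodic}

\noindent By Proposition~\ref{prop_closed}, the first closing problem is an intrinsic one. We now solve it for small $c$. In view of property (2), we make sure that the solution has no reflectional symmetry in $u$.

\subsection{Two commuting flows}
On $\R^6$ with coordinates $x=(h,j,k,l,p,r)$ we define two vector fields $\Xi=\Xi_c$ and $\Theta=\Theta_c$ by their components:
\[
\begin{array}{c|l|l}
&\Xi&\Theta\\\hline
h&j&k\\
j&-pk-V'&l\\
k&l&pk\\
l&-(r+p^2+4V)k&jk^2+pl\\
p&jk&r\\
r&kl+jpk&pk^2-2pr-3jl-3V'k
\end{array}
\]
Further, let
\[
N:=p^2+j^2+2V,\qquad I_c:=(N,\ \Theta N,\ \Theta^2N,\ \Theta^3N):\R^6\to\R^4 .
\]
All these objects depend analytically on $c\in\R$.

\begin{lem}\label{lem_flows}\
\begin{itemize}
\item[(i)] The fields $\Xi$ and $\Theta$ commute, and $I_c$ is constant along the orbits of $\Xi$.
\item[(ii)] If an analytic map $x(u,w)$ satisfies
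\begin{equation}\label{equ_system}
x_u=\Xi(x),\qquad x_w=\Theta(x),
\end{equation}
then its components $(h,p)$ are folding data. Conversely, if $(h,p)$ are folding data on a connected domain and $h_w\not\equiv0$, then $x=(h,h_u,h_w,h_{uw},p,p_w)$ satisfies (\ref{equ_system}).
\end{itemize}
\end{lem}

\begin{proof}
(i) Applied to $h,j,k,p$, both $\Xi\Theta$ and $\Theta\Xi$ give, respectively,
\[
l,\qquad -(r+p^2+4V)k,\qquad jk^2+pl,\qquad kl+jpk .
\]
Applied to $l$, both give $3jkl-pk^3-V'k^2-(r+p^2+4V)pk$. In place of $r$ we use the coordinate $q:=r+\frac12(j^2-k^2)+V$. From the table,
\[
\Xi q=0,\qquad \Theta q=-2(pr+jl+V'k),\qquad \Xi(pr+jl+V'k)=0 .
\]
Hence $[\Xi,\Theta]=0$. Finally, $\Xi N=2pjk-2j(pk+V')+2V'j=0$, and therefore $\Xi\Theta^iN=0$ for all $i$.

(ii) The first claim is read off from the table. For the converse, the equations for the derivatives of $h,j,k,p$ are the definitions together with (\ref{equ_gauss}) and (\ref{equ_p}). Moreover,
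\[
l_u=(-pk-V')_w=\Xi l,\qquad l_w=(pk)_u=\Theta l,\qquad r_u=(jk)_w=\Xi r .
\]
Now $l_{uw}=l_{wu}$ reads $k\,(r_w-\Theta r)=0$. Since $k\not\equiv0$ is analytic, $r_w=\Theta r$.
\end{proof}

In particular, along a solution of (\ref{equ_system}), $N$ is a function $N(w)$ of $w$ alone, and $I_c=(N,N',N'',N''')$.

\subsection{Explicit solutions for $c=0$}\label{subsect_flat}
Let $\wp,\zeta,\sigma$ be the Weierstrass functions of a lattice $\Lambda$ with real invariants $g_2,g_3$ (see Fact~\ref{fact_weier}). Let $a\in\R\setminus\Lambda$ satisfy $\wp'(a)<0$. We use Hermite's solutions of the Lam\'e equation,
\[
\varphi(z):=\frac{\sigma(a+z)}{\sigma(a)\sigma(z)}e^{-\zeta(a)z},\qquad
\psi(z):=-\varphi(-z)=\frac{\sigma(a-z)}{\sigma(a)\sigma(z)}e^{\zeta(a)z}.
\]
They commute with complex conjugation, have no common zero, and are of the form $1/z+O(z)$ at the origin. Under a lattice translation they are multiplied by reciprocal constants. Furthermore,
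\begin{equation}\label{equ_wronski}
\varphi\psi=\wp-\wp(a),\qquad \varphi\psi'-\varphi'\psi=\wp'(a).
\end{equation}
The first identity is (\ref{equ_addition}). Its derivative with respect to $a$ is $\varphi\psi\,(\zeta(a+z)+\zeta(a-z)-2\zeta(a))=-\wp'(a)$, which is the second.

\begin{lem}\label{lem_identity}
If $z=u+iw\notin\Lambda$ and $2iw\notin\Lambda$, then
\[
2\operatorname{Re}\big(\psi(2iw)\,\varphi(z)\,\overline{\psi(z)}\big)=-\wp'(a).
\]
\end{lem}

\begin{proof}
Put $d:=2iw$. The function
\[
\xi\mapsto\psi(d)\varphi(\xi+d)\psi(\xi)-\varphi(d)\psi(\xi+d)\varphi(\xi)
\]
is elliptic, with at most simple poles at $0$ and $-d$ modulo $\Lambda$. The residues $\psi(d)\varphi(d)-\varphi(d)\psi(d)$ and $\psi(d)\psi(-d)-\varphi(d)\varphi(-d)$ both vanish. So the function is constant, and its limit at $\xi=0$ is $\psi(d)\varphi'(d)-\varphi(d)\psi'(d)=-\wp'(a)$. Now take $\xi=\bar z$ and use $\overline{\psi(d)}=-\varphi(d)$.
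\end{proof}

For a parameter $s>0$ and $z=u+iw\notin\Lambda$ we define
\begin{equation}\label{equ_explicit}
D:=s|\varphi|^2+s^{-1}|\psi|^2,\qquad e^h:=\frac{D}{-2\wp'(a)},\qquad n:=\frac1D\big(2\varphi\bar\psi,\ s|\varphi|^2-s^{-1}|\psi|^2\big).
\end{equation}
The map $n$ takes values in $S^2\subset\C\times\R=\R^3$ and is the inverse stereographic projection of $s\varphi/\psi$. By (\ref{equ_wronski}) it induces the metric $e^{-2h}|dz|^2$. Hence $n_1:=e^hn_u$, $n_2:=e^hn_w$ and $n$ are orthonormal. For $2iw\notin\Lambda$ we put
\[
B(w):=\big(2\overline{\psi(2iw)},\,0\big)=\big(-2\varphi(2iw),\,0\big),\qquad p:=\inner{n_2,B}.
\]

\begin{prop}\label{prop_explicit}
These functions $(h,p)$ are folding data for $c=0$ and define a solution of (\ref{equ_system}). They satisfy
\begin{equation}\label{equ_N}
N(w)=4\big(\wp(a)-\wp(2iw)\big).
\end{equation}
The rotational parts of the expressions $Z^\eps$ and $\dot Z^\eps$ in (\ref{equ_UWZ}) and (\ref{equ_Zdot}) are the coordinates of $B(w)$ and $B'(w)$ in the orthonormal basis $(n_2,n_1,-\eps n)$.
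\end{prop}

\begin{proof}
The metric $e^{-2h}|dz|^2$ has curvature one, which is (\ref{equ_gauss}) for $c=0$. The frame equations of $n$ are
\[
(n_1)_u=h_wn_2-e^{-h}n,\quad (n_2)_u=-h_wn_1,\quad (n_1)_w=-h_un_2,\quad (n_2)_w=h_un_1-e^{-h}n .
\]
Lemma~\ref{lem_identity} says that $\inner{n,B}=e^{-h}$. Differentiating twice with respect to $u$ gives
\[
\inner{n_1,B}=-h_u,\qquad ph_w-e^{-2h}=-h_{uu}.
\]
Thus $h_{ww}=ph_w$ and $p_u=-h_w\inner{n_1,B}=h_uh_w$. The function $h$ is analytic on $\C\setminus\Lambda$ and $h(0,w)\to\infty$ as $w\to0$. So $h_w$ does not vanish on any open set, and Lemma~\ref{lem_flows}(ii) applies.

We have found $B=p\,n_2-h_un_1+e^{-h}n$. Hence $N=|B|^2=-4\varphi(2iw)\psi(2iw)$, which is (\ref{equ_N}). Differentiating with respect to $w$,
\[
B'=(p_w+h_u^2+e^{-2h})\,n_2+(ph_u-h_{uw})\,n_1-e^{-h}(h_w+p)\,n .
\]
Comparison with (\ref{equ_UWZ}) and (\ref{equ_Zdot}) proves the last claim.
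\end{proof}

We denote this solution of (\ref{equ_system}) by $x(u,w;s,a,\Lambda)$. To make it periodic we take the rhombic lattice
\[
\Lambda_0:=\pi\Z+\big(\tfrac\pi2+ib\big)\Z,\qquad b:=\tfrac12\ln2 .
\]
Its points have imaginary parts in $b\Z$, its real points are $\pi\Z$, and its purely imaginary points are $2ib\Z$. Therefore $\wp'<0$ on $(0,\frac\pi2)$. For $a\in(0,\frac\pi2)$ and $w\in(0,\frac b2)$, the solution is defined for all $u\in\R$, and $\varphi$, $\psi$, $\wp'$ are finite and non-zero at $2iw$.

With $\eta:=\zeta(z+\pi)-\zeta(z)$ and $m(a):=\eta a-\pi\zeta(a)$, we have $\varphi(z+\pi)=e^{m(a)}\varphi(z)$ and $\psi(z+\pi)=e^{-m(a)}\psi(z)$. By (\ref{equ_explicit}),
\begin{equation}\label{equ_shift}
x(u+\pi,w;s,a,\Lambda_0)=x(u,w;se^{2m(a)},a,\Lambda_0).
\end{equation}

\begin{lem}\label{lem_sign}
The function $m$ has an isolated zero $a_0\in(0,\frac\pi2)$ at which it changes sign.
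\end{lem}

\begin{proof}
For $\Lambda_0$ the product formula (\ref{equ_product}) holds with $\mu=-\frac12$. Its logarithmic derivative gives
\[
m(a)=-\pi\cot a\,\Big(1+8\sin^2a\sum_{i\ge1}\frac{\mu^i}{1-2\mu^i\cos2a+\mu^{2i}}\Big).
\]
The bracket is analytic on $[0,\frac\pi2]$ and equals $1$ at $a=0$. At $a=\frac\pi2$ the sum is $\sum\mu^i/(1+\mu^i)^2$. Its first term is $-2$, the other odd terms are negative, and the even terms add up to less than $\frac13$. So the bracket is negative at $\frac\pi2$.
\end{proof}

Take $a=a_0$. Since $\varphi/\psi$ is not constant, we can fix $w_0\in(0,\frac b2)$ such that $|\varphi|\not\equiv|\psi|$ on the line $\operatorname{Im}z=w_0$. By (\ref{equ_shift}), the point
\[
x_*:=x(0,w_0;2,a_0,\Lambda_0)
\]
returns to itself after time $\pi$ under the flow of $\Xi_0$.

\begin{prop}\label{prop_base}
The orbit of $x_*$ has the following properties.
\begin{itemize}
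\item[(i)] There is no $u_1\in\R$ with $h(u_1-u,w_0)=h(u,w_0)$ for all $u$.
\item[(ii)] $N'(w_0)\neq0$, and $B(w_0)$, $B'(w_0)$ are linearly independent.
\item[(iii)] The differential of $I_0$ at $x_*$ has rank four. The partial derivatives $x_u$ and $x_s$ form a basis of its kernel.
\end{itemize}
\end{prop}

\begin{proof}
(i) On the line $w=w_0$ we have
\[
D(u)=sC(u)+s^{-1}C(-u),\qquad C(u):=\varphi(u+iw_0)\varphi(u-iw_0),
\]
where $C(u)=|\varphi|^2$ and $C(-u)=|\psi|^2$ for real $u$. For $s=2$, regard $D$ as a $\pi$-periodic meromorphic function of $u\in\C$. Its poles lie in $\pm iw_0+\Lambda_0$. The residue at $iw_0$ is $2\varphi(2iw_0)+\frac12\psi(2iw_0)$, which is non-zero because $|\varphi(2iw_0)|=|\psi(2iw_0)|\ne0$.

If $D(u_1-u)=D(u)$, then $u_1-iw_0$ is a pole. Since $2w_0\notin b\Z$, this forces $u_1\in\pi\Z$. Then $D$ is even, so $C$ is even, contrary to the choice of $w_0$.

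(ii) By (\ref{equ_N}), $N'(w_0)=-8i\wp'(2iw_0)\neq0$. Regarding $B$ as a non-zero complex number, we have $B/\bar B=-(\varphi/\psi)(2iw)$. By (\ref{equ_wronski}) this function has non-zero derivative, hence so does $\arg B$.

(iii) The value $I_0(x(u,w;s,a,\Lambda))=(N,N',N'',N''')$ depends only on $(w,a,g_2,g_3)$. Write $P:=\wp(2iw)$. From (\ref{equ_N}) and the differential equation of $\wp$ we obtain, near the base values,
\[
P=-\frac{N'''}{48N'},\qquad g_2=12P^2-\frac{N''}{8},\qquad g_3=4P^3-g_2P+\frac{(N')^2}{64},\qquad \wp(a)=P+\frac N4 .
\]
Since $\wp'(2iw_0)\ne0$ and $\wp'(a_0)\neq0$, these formulas and the implicit function theorem recover $(w,a,g_2,g_3)$ smoothly from $(N,N',N'',N''')$. The map between these two quadruples therefore has rank four, and so has $I_0$ at $x_*$.

The vectors $x_u$ and $x_s$ lie in the kernel, and it remains to see that they are independent. Both solve the linearized equation along the orbit. Hence a relation $\lambda_1x_u+\lambda_2x_s=0$ at $x_*$ holds along the whole orbit, and gives
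\[
\lambda_1D'(u)+\lambda_2\big(C(u)-\tfrac14C(-u)\big)=0 .
\]
Integration over a period yields $\frac34\lambda_2\int_0^\pi C\,du=0$, so $\lambda_2=0$. By (i), $D$ is not constant, so $\lambda_1=0$.
\end{proof}

\subsection{Passing to non-zero curvature}

\begin{thm}\label{thm_periodic}
There is a constant $L_0$ such that, for every $c\neq0$ with $|c|$ sufficiently small, there are folding data $(h,p)$ on a strip $\R\times J$ with $w_0\in J$ that have the following properties.
\begin{itemize}
\item[(i)] They are non-degenerate and periodic in $u$. The curves $f^\pm(\cdot,w_0)$ are closed and have length at most $L_0$.
\item[(ii)] There is no $u_1\in\R$ with $h(u_1-u,w_0)=h(u,w_0)$ for all $u$. For no $w\in J$ is $h(\cdot,w)$ constant.
\item[(iii)] $N=p^2+h_u^2+2V(h)$ is a strictly monotone function of $w\in J$ alone.
\end{itemize}
\end{thm}

\begin{proof}
Choose affine functions $\xi_1,\xi_2$ on $\R^6$ that vanish at $x_*$ and whose differentials are dual to the vectors $x_u,x_s$ at $x_*$. By Proposition~\ref{prop_base}(iii), the map $(c,x)\mapsto(c,I_c(x),\xi_1(x),\xi_2(x))$ is a local diffeomorphism at $(0,x_*)$. So $(I_c,\xi_1,\xi_2)$ is injective on a fixed neighbourhood $\mathcal O$ of $x_*$ for all small $c$.

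The hyperplane $\Sigma:=\{\xi_1=0\}$ is transversal to $\Xi_0(x_*)=x_u$. For $(c,x)\in\R\times\Sigma$ near $(0,x_*)$, the $\Xi_c$-orbit of $x$ therefore meets $\Sigma\cap\mathcal O$ at a unique time $\ell_c(x)$ near $\pi$, in a point $\Pi_c(x)$. Both depend continuously on $(c,x)$. By Lemma~\ref{lem_flows}(i), $I_c\circ\Pi_c=I_c$. Hence
\begin{equation}\label{equ_fixed}
\Pi_c(x)=x\quad\Longleftrightarrow\quad\xi_2(\Pi_c(x))=\xi_2(x).
\end{equation}

For $(s,a)$ near $(2,a_0)$ let $\hat x(s,a)$ be the point $x(u,w_0;s,a,\Lambda_0)\in\Sigma$ with $u$ near $0$. By (\ref{equ_shift}),
\[
\Pi_0(\hat x(s,a))=\hat x(se^{2m(a)},a).
\]
Since $\partial_s(\xi_2\circ\hat x)=1$ at $(2,a_0)$, the function
\[
d_c(a):=\xi_2\big(\Pi_c(\hat x(2,a))\big)-\xi_2\big(\hat x(2,a)\big)
\]
has, for $c=0$ and $a$ near $a_0$, the same sign as $m(a)$. By Lemma~\ref{lem_sign} and the intermediate value theorem, $d_c$ has a zero $a_c$ for all small $c$, with $a_c\to a_0$ as $c\to0$. By (\ref{equ_fixed}), the point $x_c:=\hat x(2,a_c)$ lies on a closed orbit of $\Xi_c$ with period $\ell:=\ell_c(x_c)$. As $c\to0$, we have $x_c\to x_*$ and $\ell\to\pi$.

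This orbit is compact, so
\[
x(u,w):=\exp\big((w-w_0)\Theta_c\big)\exp(u\,\Xi_c)\,x_c
\]
is defined on a strip $\R\times J$. It is analytic and $\ell$-periodic in $u$, and it solves (\ref{equ_system}) because the fields commute. By Lemma~\ref{lem_flows}(ii) it gives periodic folding data. Along $w=w_0$ it converges to the orbit of $x_*$ as $c\to0$, uniformly on bounded intervals.

(i) The determinants in Definition~\ref{def_nondeg} are continuous functions of $x_c$ and $\sqrt c$. By Propositions~\ref{prop_explicit} and \ref{prop_base}(ii), they converge to $|B(w_0)\times B'(w_0)|^2\neq0$. So the data are non-degenerate for small $c$. By Proposition~\ref{prop_closed} the curves $f^\pm(\cdot,w_0)$ close after the length $\int_0^{2\ell}e^{h(u,w_0)}du$, which stays bounded as $c\to0$.

(ii) Suppose that $h(\cdot,w_0)$ had a reflectional symmetry for a sequence $c\to0$. By periodicity we can take $u_1\in[0,\ell]$, and a convergent subsequence contradicts Proposition~\ref{prop_base}(i). In particular $h(\cdot,w_0)$ is not constant. After shrinking $J$, no $h(\cdot,w)$ is constant.

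(iii) By Proposition~\ref{prop_base}(ii), $N'(w_0)=(\Theta_cN)(x_c)\neq0$ for small $c$. We shrink $J$ once more.
\end{proof}

\section{Bonnet tori: closedness and non-congruence}\label{sect_tori}

\noindent From now on we fix a small $c\neq0$ and folding data as in Theorem~\ref{thm_periodic}. Every folding curve then yields two cylinders with the same metric and mean curvature. It remains to choose the curve well.

\subsection{Closing both cylinders at once}
Fix $\delta>0$ with $J_\delta:=[w_0-\delta,w_0+\delta]\subset J$. We look for a folding curve which, before it is reparametrized by arc-length, has the form
\begin{equation}\label{equ_curve}
w(t)=w_0+\delta\cos t,\qquad y(t)=\int_0^t\beta .
\end{equation}
Equation (\ref{equ_Phi}) does not depend on the parametrization. Thus $\Psi_\beta:=(\Phi^+,\Phi^-,e^y)$ is the solution of
\[
\frac{d\Psi_\beta}{dt}=\beta(t)\,\Psi_\beta\,X(w(t)),\qquad\Psi_\beta(0)=\Id,\qquad\text{where } X:=(Y^+,Y^-,1),
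\]
in the matrix group $G_c\times G_c\times\R_{>0}$. The next lemma closes all three components. We do not need to know which subgroup the folding fields generate.

\begin{lem}\label{lem_control}
For every $\varrho>0$ there is an integer $\nu\geq1$ with the following property. For any real numbers $\beta_0,\dots,\beta_{2\nu-1}$ there is a trigonometric polynomial $\beta$ of period $2\pi\nu$ such that
\begin{equation}\label{equ_interpol}
\beta(i\pi)=\beta_i\quad(0\le i<2\nu),\qquad \beta'(0)=1,
\end{equation}
and
\[
\int_0^{2\pi\nu}|\beta|\,dt<\varrho,\qquad\Psi_\beta(2\pi\nu)=\Id .
\]
\end{lem}

\begin{proof}
Let $\mathfrak k$ be the Lie algebra generated by the $X(w)$, $w\in J_\delta$, and let $K$ be the corresponding connected Lie subgroup, with its own manifold structure. For any $\nu$ consider the end-point map
\[
E:L^1[0,2\pi\nu]\to K,\qquad E(\beta):=\Psi_\beta(2\pi\nu).
\]
As a matrix-valued map it is a convergent series of iterated integrals, and so it is smooth. Since Lie subgroups are weakly embedded, it is also smooth as a map to $K$. Variation of constants gives
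\[
dE_\beta(\gamma)\,E(\beta)^{-1}=\int_0^{2\pi\nu}\gamma(t)\Ad_{\Psi_\beta(t)}X(w(t))\,dt .
\]
As $\gamma$ varies, the right-hand side fills the subspace
\[
S_\beta:=\operatorname{span}\{\Ad_{\Psi_\beta(t)}X(w(t)):0\le t\le2\pi\nu\}\subset\mathfrak k .
\]

\emph{A regular point of $E$.} Among all $\nu$ and all $\beta$ with $\|\beta\|_1<\varrho/2$, choose a pair for which $\dim S_\beta$ is maximal. Put $S:=\Ad_{E(\beta)}^{-1}S_\beta$. Let $\gamma$ be a function on any number of periods of $w$ with $\|\gamma\|_1<\varrho/2-\|\beta\|_1$. Concatenate $\beta$, then $\gamma$, then the zero function on one more period. The subspace belonging to this concatenation contains $S_\beta$, so by maximality it equals $S_\beta$. Looking at the last period, we find
\[
\Ad_{E(\gamma)}X(w)\in S\qquad\text{for all }w\in J_\delta .
\]
Let $w_1,\dots,w_n\in J_\delta$ and let $t_1,\dots,t_n$ be small real numbers. In the $i$-th period, let $\gamma$ have constant sign and integral $t_i$, and let it concentrate at a time where $w(t)=w_i$. In the limit we obtain
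\[
\Ad_{\exp(t_1X(w_1))\cdots\exp(t_nX(w_n))}X(w)\in S .
\]
Differentiating once in each $t_i$ at $0$ shows that $S$ contains $[X(w_1),[\dots,[X(w_n),X(w)]\dots]]$. These elements, for $n\ge0$, span $\mathfrak k$. Hence $S_\beta=\mathfrak k$.

\emph{Reflection.} Extend $\beta$ to $[0,4\pi\nu]$ by $\beta(t):=-\beta(4\pi\nu-t)$. Since $w(4\pi\nu-t)=w(t)$, we have $\Psi_\beta(t)=\Psi_\beta(4\pi\nu-t)$. Replace $\nu$ by $2\nu$ and call the extended function $\bar\beta$. Then $\|\bar\beta\|_1<\varrho$ and $E(\bar\beta)=\Id$, and $E$ is a submersion at $\bar\beta$.

\emph{Approximation.} For any prescribed right-hand sides in (\ref{equ_interpol}), the trigonometric polynomials of period $2\pi\nu$ with these data are dense in $L^1$. Indeed, smooth periodic functions with these data are dense, because the data can be adjusted by bump functions of arbitrarily small $L^1$-norm. Such a function can be approximated in $C^1$ by trigonometric polynomials, and the remaining small error in the data is removed by trigonometric interpolation.

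In particular, there is a space $\Gamma$ of trigonometric polynomials with zero data that $dE_{\bar\beta}$ maps isomorphically onto $\mathfrak k$. By the implicit function theorem, for every $\hat\beta$ close to $\bar\beta$ in $L^1$ there is $\gamma\in\Gamma$ with $E(\hat\beta+\gamma)=\Id$, and $\gamma\to0$ as $\hat\beta\to\bar\beta$. Take for $\hat\beta$ a trigonometric polynomial that satisfies (\ref{equ_interpol}) and is sufficiently close to $\bar\beta$. Then $\hat\beta+\gamma$ has all the required properties.
\end{proof}

\noindent\textbf{Construction.} Given $\delta$ and $\varrho$, we obtain two tori as follows:
\begin{itemize}
\item put $C_0:=\max|h_w|+\max|p|$, where the maxima are taken over $\R\times J_\delta$;
\item choose $\beta_0\in(0,1)$ with $\delta/\beta_0^2>C_0$, and put $\beta_i:=1$ for $i\ge1$;
\item take $\nu$ and $\beta$ from Lemma~\ref{lem_control}, and parametrize the curve (\ref{equ_curve}) by arc-length $v$, with $v=0$ at $t=0$;
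\item let $\tilde f^\pm$ be the lifted-foldings of $f^\pm$ along this curve.
\end{itemize}
The curve is regular, because $\beta\ne0$ at the critical points $t\in\pi\Z$ of $w$. It is analytic and closed; let $L$ be the length corresponding to $0\le t\le2\pi\nu$. Since $\Psi_\beta(2\pi\nu)=\Id$, both $\Phi^+$ and $\Phi^-$ are $L$-periodic. Together with Proposition~\ref{prop_closed}, this shows that $\tilde f^+$ and $\tilde f^-$ are analytic immersions of the same torus
\[
T^2=\R^2/(2\ell\Z\times L\Z).
\]

The curvature of the curve (\ref{equ_curve}) is
\[
\frac{\delta\,\big(\beta(t)\cos t-\beta'(t)\sin t\big)}{\big(\delta^2\sin^2t+\beta(t)^2\big)^{3/2}} .
\]
Its absolute value at $t=i\pi$ is $\delta/\beta_i^2$, and its $t$-derivative at $0$ is $-3\delta/\beta_0^3$. In terms of $v$, we therefore have:
\begin{itemize}
\item[(a)] $v=0$ is a critical point of $w$, and $|\theta'(v)|<\theta'(0)$ at every critical point $v\notin L\Z$ of $w$;
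\item[(b)] $\theta'(0)\,\theta''(0)\neq0$;
\item[(c)] $A_2(u,0)>\max_{\R^2}|A_1|$ for all $u\in\R$.
\end{itemize}
Here (c) follows from $\theta'(0)>C_0$ and (\ref{equ_A}).

\subsection{Non-congruence}
The two immersions have different second fundamental forms, so they are not congruent as maps. To obtain (2) we must also exclude congruences after a reparametrization. We write $\tilde h(u,v):=h(u,w(v))$.

\begin{lem}\label{lem_nonconst}
Neither $2H=e^{-\tilde h}(A_1+A_2)$ nor $e^{\tilde h}(A_2-A_1)$ is constant.
\end{lem}

\begin{proof}
Since $y$ is periodic, $\sin\theta(v_0)=0$ for some $v_0$. Along $v=v_0$ the two functions are $e^{\mp\tilde h}\theta'(v_0)$. By Theorem~\ref{thm_periodic}(ii), $\tilde h(\cdot,v_0)$ is not constant. So if one of the two functions is constant, it vanishes identically. Then $|A_1|\equiv|A_2|$, which contradicts (c).
\end{proof}

\begin{prop}\label{prop_noncongr}
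There is no isometry $T$ of $\Q_c$, orientation preserving or not, with $T\tilde f^+(\Omega)\subset\tilde f^-(\R^2)$ for a non-empty open set $\Omega\subset\R^2$.
\end{prop}

\begin{proof}
Suppose that $T$ and $\Omega$ exist. The image of $\tilde f^-$ is a finite union of compact embedded discs. By Baire's theorem we may shrink $\Omega$ to a disc on which $T\tilde f^+=\tilde f^-\circ\kappa$, where $\kappa$ is an isometry of the metric $\mathrm I$ from $\Omega$ onto an open set. As $\tilde h$ is bounded and analytic, Fact~\ref{fact_myers} extends $\kappa$ to an isometry of $(\R^2,\mathrm I)$. This is a conformal or anticonformal diffeomorphism of the plane, hence a similarity. Its ratio $\lambda$ satisfies $\lambda e^{\tilde h\circ\kappa}=e^{\tilde h}$. Iterating, and using again that $\tilde h$ is bounded, we get $\lambda=1$.

By analyticity, $T\tilde f^+=\tilde f^-\circ\kappa$ holds on all of $\R^2$. Thus, for a sign $\chi=\pm1$,
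\begin{equation}\label{equ_kappa}
\tilde h\circ\kappa=\tilde h,\qquad \kappa^*\II^-=\chi\,\II^+ .
\end{equation}
Let the linear part of $\kappa$ map $\partial_u$ to $\cos\omega\,\partial_u+\sin\omega\,\partial_v$. By (\ref{equ_forms}), the off-diagonal entry of the second equation is
\[
\big(e^{\tilde h}(A_2-A_1)\big)\circ\kappa\cdot\sin\omega\cos\omega-\cos2\omega=\pm1 .
\]
Lemma~\ref{lem_nonconst} therefore gives $\sin\omega\cos\omega=0$. If $\kappa$ interchanged the two coordinate directions, we would have $|A_1\circ\kappa|=|A_2|$, contrary to (c). Hence
\[
\kappa(u,v)=(\eps_1u+u_1,\ \eps_2v+v_1)
\]
with signs $\eps_1,\eps_2$, and (\ref{equ_kappa}) gives
\begin{equation}\label{equ_signs}
\chi=-\eps_1\eps_2,\qquad A_1\circ\kappa=\chi A_1,\qquad A_2\circ\kappa=\chi A_2 .
\end{equation}

Next we recover the folding curve from the surface. The functions
\[
h_w^2=\tilde h_v^2+A_1^2,\qquad p\,h_w=-\tilde h_{uu}-V'(\tilde h),
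\]
evaluated at $(u,w(v))$, are invariant under $\kappa$. Moreover $h_w\not\equiv0$. Otherwise $h(\cdot,w_0)$ would be a periodic solution of $h_{uu}=-V'(h)$, and thus symmetric about a maximum point, contrary to Theorem~\ref{thm_periodic}(ii). By analyticity, $p^2$ is invariant under $\kappa$, and then so is $N(w(v))=p^2+\tilde h_u^2+2V(\tilde h)$. Theorem~\ref{thm_periodic}(iii) now yields
\[
w(\eps_2v+v_1)=w(v).
\]
Since $(\theta')^2(1-(w')^2)=(w'')^2$ and $w'(0)=0$, the analytic function $(\theta')^2$ has the same symmetry. By (a), $v_1\in L\Z$. By (b), $(\theta')^2$ is not even, so $\eps_2=1$.

Two cases remain. If $\eps_1=-1$, then $h(u_1-u,w)=h(u,w)$ for all $w\in J_\delta$, contrary to Theorem~\ref{thm_periodic}(ii). If $\eps_1=1$, then (\ref{equ_signs}) gives $A_2(u+u_1,0)=-A_2(u,0)$, contrary to (c).
\end{proof}

\noindent We can now put the pieces together.

\begin{thm}\label{thm_main}
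Let $\Q$ be the 3-sphere or hyperbolic 3-space, of any non-zero constant curvature, and let $\mathcal U\subset\Q$ be a non-empty open set. Then there are two real analytic immersions $\tilde f^+,\tilde f^-:T^2\to\mathcal U$ with the same induced metric and the same non-constant mean curvature function, such that no isometry of $\Q$ maps an open piece of $\tilde f^+$ into the image of $\tilde f^-$.
\end{thm}

\begin{proof}
Let $\Q=\Q_{c_1}$, and let $c$ be small and of the same sign as $c_1$. The Construction gives two analytic tori in $\Q_c$. They have property (1) by Theorem~\ref{thm_fold} and Lemma~\ref{lem_nonconst}, and property (2) by Proposition~\ref{prop_noncongr}.

For fixed $c$, the motions $\Phi^\pm$ tend to $\Id$ uniformly as $\delta,\varrho\to0$, because $\|\beta\|_1<\varrho$. So we can arrange that $\tilde f^\pm$ lies within distance $1$ of the curve $f^\pm(\cdot,w_0)$. These two curves have length at most $L_0$ and share the point $f^\pm(0,w_0)$. Hence both tori lie in one ball of radius $L_0+1$.

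Multiplying all lengths by $\sqrt{c/c_1}$ turns $\Q_c$ into $\Q$ and preserves (1) and (2). The radius becomes $\sqrt{c/c_1}\,(L_0+1)$. For sufficiently small $|c|$, an isometry of $\Q$ moves this ball into $\mathcal U$.
\end{proof}

\begin{cor}
For every $c\in\R$ there are a metric on the torus and a non-constant function $H$ for which there exist, up to congruence, exactly two isometric immersions into $\Q_c$ with mean curvature $H$.
\end{cor}

\begin{proof}
There are at most two by the theorem of Lawson and Tribuzy \cite{LT} quoted in the Introduction. Two are provided by \cite{BHS1} for $c=0$, and by Theorem~\ref{thm_main} for $c\neq0$.
\end{proof}

\begin{rem}
An isometry between small balls of $\Q_c$ extends to all of $\Q_c$. Since the tori can be made arbitrarily small and (2) excludes even local congruences, Theorem~\ref{thm_main} holds in every oriented Riemannian 3-manifold of constant non-zero curvature, for instance in every closed oriented hyperbolic 3-manifold.
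\end{rem}

\appendix
\section{Space forms and elliptic functions}

\noindent For $c\neq0$ we equip $\R^4$ with the quadratic form $x_0^2/c+x_1^2+x_2^2+x_3^2$. The space form $\Q_c$ is the component through $(1,0,0,0)$ of the quadric on which this form equals $1/c$, and $G_c$ is the identity component of the orthogonal group of the form. The columns $(f,e_1,e_2,e_3)$ of an element of $G_c$ are a point of $\Q_c$ and a positive orthonormal basis of its tangent space. The Lie algebra $\mathfrak g_c$ consists of the matrices
\[
(\rho\,|\,\tau):=\begin{pmatrix}0&-c\,\tau^{\top}\\ \tau&\rho\times\end{pmatrix},\qquad\rho,\tau\in\R^3,
\]
where $\rho\times$ is the matrix of the cross product with $\rho$. Their commutator is (\ref{equ_bracket}).

If $F=(f,e_1,e_2,e_3)$ satisfies $F^{-1}dF=(\rho\,|\,\tau)$, then $df=\sum\tau_ie_i$ and $de_3=\rho_2e_1-\rho_1e_2-c\tau_3f$. This gives:

\begin{fact}\label{fact_frame}
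Suppose that a $G_c$-valued map $F(u,v)$ satisfies
\[
F^{-1}F_u=(\eps e^{-h},-A_1,-h_v\ |\ e^h,0,0),\qquad F^{-1}F_v=(A_2,-\eps e^{-h},h_u\ |\ 0,e^h,0).
\]
Then $f$ is an immersion with positive unit normal $e_3$, and
\[
\inner{df,df}=e^{2h}(du^2+dv^2),\qquad -\inner{df,de_3}=e^h(A_1du^2+A_2dv^2)+2\eps\,du\,dv .
\]
\end{fact}

\begin{fact}\label{fact_central}
Let $X_1,X_2\in\mathfrak g_c$ be such that $\pi X_1$, $\pi X_2$, $\pi X_1\times\pi X_2$ is a basis of $\C^3$ for both $\pi=\pi_+$ and $\pi=\pi_-$. If $M\in G_c$ commutes with $X_1$ and $X_2$, then $M=\pm\Id$.
\end{fact}

\begin{proof}
By (\ref{equ_bracket}), $(\pi_+,\pi_-)$ is a Lie algebra isomorphism from $\mathfrak g_c\otimes\C$ onto $(\C^3,\times)\oplus(\C^3,\times)$. Since $G_c$ is connected, $\Ad_M$ preserves both summands. On each it is an automorphism fixing $\pi X_1$ and $\pi X_2$, hence a basis. So $M$ commutes with $\mathfrak g_c$, which acts irreducibly on $\C^4$. By Schur's lemma $M$ is a scalar, and thus $\pm\Id$.
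\end{proof}

\begin{fact}[{\cite[Chapter VI, \S6]{KN}}]\label{fact_myers}
An isometry between two connected open subsets of a complete, simply connected, real analytic Riemannian manifold extends to an isometry of the whole manifold.
\end{fact}

\begin{fact}[{\cite[Chapter 23]{DLMF}}]\label{fact_weier}
The Weierstrass functions $\sigma$, $\zeta=\sigma'/\sigma$ and $\wp=-\zeta'$ of a lattice $\Lambda$ depend analytically on the invariants $g_2,g_3$. The invariants are real if and only if $\bar\Lambda=\Lambda$, and then the three functions commute with complex conjugation. The function $\sigma$ is odd and entire, with simple zeros exactly on $\Lambda$. For $\lambda\in\Lambda$ it satisfies $\sigma(z+\lambda)=\pm\sigma(z)e^{\eta_\lambda(z+\lambda/2)}$, where $\eta_\lambda=\zeta(z+\lambda)-\zeta(z)$. The zeros of $\wp'$ are the points $z\notin\Lambda$ with $2z\in\Lambda$, and
\begin{equation}\label{equ_addition}
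(\wp')^2=4\wp^3-g_2\wp-g_3,\qquad \wp(z)-\wp(a)=\frac{\sigma(a+z)\sigma(a-z)}{\sigma(a)^2\sigma(z)^2}.
\end{equation}
If $\Lambda=\pi\Z+\lambda\Z$ with $\operatorname{Im}\lambda>0$, and $\mu:=e^{2i\lambda}$, then
\begin{equation}\label{equ_product}
\sigma(z)=e^{\eta_\pi z^2/(2\pi)}\,\sin z\,\prod_{n\geq1}\frac{1-2\mu^n\cos2z+\mu^{2n}}{(1-\mu^n)^2}.
\end{equation}
\end{fact}

\begin{thebibliography}{99}

\bibitem{BHS1} A.~I. Bobenko, T.~Hoffmann, and A.~O. Sageman-Furnas. Compact Bonnet pairs: isometric tori with the same curvatures. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 142:241--293, 2025.

\bibitem{BHS2} A.~I. Bobenko, T.~Hoffmann, and A.~O. Sageman-Furnas. Isothermic tori with one family of planar curvature lines and area constrained hyperbolic elastica. arXiv:2312.14956, 2023.

\bibitem{Chow} W.-L. Chow. \"Uber Systeme von linearen partiellen Differentialgleichungen erster Ordnung. \emph{Math. Ann.}, 117:98--105, 1939.

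\bibitem{Dar} G.~Darboux. \emph{Le\c{c}ons sur la th\'eorie g\'en\'erale des surfaces}, volume IV, pages 217--238. Gauthier-Villars, Paris, 1896.

\bibitem{FHM} I.~Fern\'andez, L.~Hauswirth, and P.~Mira. Free boundary minimal annuli immersed in the unit ball. arXiv:2208.14998, 2022.

\bibitem{GMM} J.~A. G\'alvez, A.~Mart\'inez, and P.~Mira. The Bonnet problem for surfaces in homogeneous 3-manifolds. \emph{Comm. Anal. Geom.}, 16:907--935, 2008.

\bibitem{HS} T.~Hoffmann and G.~Szewieczek. Isothermic nets with spherical parameter lines from discrete holomorphic maps. arXiv:2403.13476, 2024.

\bibitem{JMN} G.~R. Jensen, E.~Musso, and L.~Nicolodi. Compact surfaces with no Bonnet mate. \emph{J. Geom. Anal.}, 28, 2018.

\bibitem{KPP} G.~Kamberov, F.~Pedit, and U.~Pinkall. Bonnet pairs and isothermic surfaces. \emph{Duke Math. J.}, 92:637--644, 1998.

\bibitem{KN} S.~Kobayashi and K.~Nomizu. \emph{Foundations of Differential Geometry}, volume I. Interscience, New York, 1963.

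\bibitem{LT} H.~B. Lawson, Jr. and R.~de~A. Tribuzy. On the mean curvature function for compact surfaces. \emph{J. Differential Geom.}, 16:179--183, 1981.

\bibitem{DLMF} F.~W.~J. Olver, D.~W. Lozier, R.~F. Boisvert, and C.~W. Clark, editors. \emph{NIST Handbook of Mathematical Functions}. Cambridge University Press, 2010.

\bibitem{Sab} I.~Kh. Sabitov. Isometric surfaces with a common mean curvature and the problem of Bonnet pairs. \emph{Sb. Math.}, 203:111--152, 2012.

\bibitem{Spr} B.~A. Springborn. Bonnet pairs in the 3-sphere. In \emph{Differential Geometry and Integrable Systems}, volume 308 of \emph{Contemp. Math.} Amer. Math. Soc., 2002.

\bibitem{Sus} H.~J. Sussmann. Orbits of families of vector fields and integrability of distributions. \emph{Trans. Amer. Math. Soc.}, 180:171--188, 1973.

\bibitem{Wen} H.~C. Wente. Constant mean curvature immersions of Enneper type. \emph{Mem. Amer. Math. Soc.}, 100(478), 1992.

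\end{thebibliography}

\end{document}
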